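# The Keller–Segel flow at critical mass in a bounded domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We study the Keller–Segel system with Neumann boundary conditions on a smooth bounded planar domain at the critical mass $4\pi$. In the parabolic-elliptic case all solutions are global, and concentrating solutions follow a two-dimensional shadow flow like the one found by Struwe for the prescribed curvature flow on the disc. Its components are the derivative of the boundary Robin function $\gamma$ and the boundary curvature $\kappa$. If $\kappa\neq0$ at the critical points of $\gamma$, unbounded solutions exist exactly when $\kappa>0$ at one of these points, and each of them concentrates exponentially fast at such a point. We deduce that also the fully parabolic system has an open set of unbounded solutions of mass $4\pi$ in every domain with positive boundary curvature.*

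**Keywords.** Keller–Segel system, critical mass, blow-up in infinite time.

## 1. Background and results

### 1.1. The critical mass

Let $\Omega\subset\mathbb R^2$ be a smooth bounded domain with outer normal $\nu$. Let $\kappa$ be the curvature of $\partial\Omega$, with $\kappa=1$ for the unit disc. The Keller–Segel model [14] of chemotaxis is the system
$$\rho_t=\operatorname{div}(\nabla\rho-\rho\nabla v),\quad \tau v_t=\Delta v-\alpha v+\rho-\beta\ \text{ in }\Omega,\qquad \partial_\nu\rho=\partial_\nu v=0\ \text{ on }\partial\Omega \tag{1.1}$$
for a density $\rho\ge0$, whose mass $m=\int\rho$ is conserved. We treat both standard versions: either $\alpha=1$, $\beta=0$, or, as in Jäger–Luckhaus [12], $\alpha=0$, $\beta=m/|\Omega|$, $\int v=0$.

Solutions with $m<4\pi$ are global and bounded, by Nagai–Senba–Yoshida [16], Biler [1], and Gajewski–Zacharias [9]. For $m>4\pi$ boundedness fails. See Nagai [15] for $\tau=0$, and Horstmann–Wang [11] for $\tau>0$, $m\notin4\pi\mathbb N$. These results leave open what happens when $m=4\pi$.

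More is known about two related problems, with $\tau=0$ and critical mass $8\pi$. In the whole plane, blow-up in infinite time was proved by Blanchet–Carrillo–Masmoudi [3], and rates were found in [7], [10]. For Dirichlet conditions on $v$ it was studied in [2], [13], [17].

For the Neumann problem, Senba and Suzuki [19], [22] described the form that blow-up in infinite time must take, and del Pino–Wei [8] constructed concentrating steady states with mass tending to $4\pi$. We are not aware of an earlier result that decides in which domains, and at which points, solutions of mass $4\pi$ actually blow up.

From now on $m=4\pi$, and $\tau=0$ unless stated otherwise.

### 1.2. Variational structure

Write $v=G\rho$, where $G$ is the Neumann Green's function. Set $\mu=\log\rho-v$ and
$$F(\rho)=\int\rho\log\rho-\frac12\int\rho v,\qquad D(\rho)=\int\rho|\nabla\mu|^2.$$
Then $\rho_t=\operatorname{div}(\rho\nabla\mu)$ and $dF/dt=-D$. Jensen's inequality gives
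$$F\ge\frac12\int(|\nabla v|^2+\alpha v^2)-4\pi\log\int e^v-C.$$
With $\bar v$ the mean of $v$, the inequality of Chang–Yang [4], Proposition 2.3, yields
$$\log\int e^v\le\frac1{8\pi}\int|\nabla v|^2+\bar v+C.$$
Since $\bar v$ is fixed, $F$ is bounded from below. On the whole interval of existence we therefore have
$$\int D\,dt\le F(\rho_0)-\inf F<\infty. \tag{1.2}$$

We use the standard local theory [1], [16], [18]. Non-negative data $\rho_0\in C(\bar\Omega)$, together with $v_0\in C^1(\bar\Omega)$ if $\tau>0$, determine a unique solution. It is smooth with $\rho>0$ for $t>0$, depends continuously on the data, and can be continued as long as $\rho$ is bounded. A bound for $\rho$ in $L^2$ implies a bound in $L^\infty$. Open sets of data are understood within the data of mass $4\pi$.

### 1.3. The shadow flow

Struwe [21], building on [20], studies a gradient flow for conformal metrics on the disc which either converges or concentrates at a boundary point. In the second case, Kazdan–Warner identities for conformal vector fields tangent to the boundary reduce the dynamics to a "shadow flow" for the center of mass. The sign of its normal component decides whether concentration can persist.

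We carry this idea over to (1.1). Define the boundary Robin function and its critical set by
$$\gamma(a)=\lim_{p\to a}\Big(G(p,a)+\frac1\pi\log|p-a|\Big),\qquad \mathcal Z=\{a\in\partial\Omega;\ \gamma_s(a)=0\},$$
where $s$ is arc length. We measure concentration by
$$W(\rho)=\min_{a\in\partial\Omega}\int|p-a|^2\rho\,dp,$$
and call a minimizing $a$ a *center* of $\rho$.

We show that the center moves with velocity close to $2\pi\gamma_s$, and that near $\mathcal Z$ the sign of $-\kappa$ governs the evolution of $W$. The role of the Robin function is known from [8], [17], [22]; the main point here is the second assertion. In contrast to [21], the mass outside the bubble enters at leading order. We control it by means of suitable test functions, without linearizing the flow.

### 1.4. Main results

We say that a global solution *collapses at* $a\in\partial\Omega$ if $\rho(t)\rightharpoonup4\pi\delta_a$ as $t\to\infty$ and if, with constants $0<c<C$,
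$$e^{-Ct}\le W(\rho(t))\le e^{-ct}\quad\text{for large }t.$$
Half of the mass lies within distance $C\sqrt W$ of a center, so $\|\rho(t)\|_{L^\infty}$ then grows at least exponentially.

**Theorem 1.1.** *i) Every solution of mass $4\pi$ exists for all time.*

*ii) Suppose that $\kappa\ne0$ on $\mathcal Z$. Then every such solution either is bounded or collapses at a point $a\in\mathcal Z$ with $\kappa(a)>0$.*

**Theorem 1.2.** *Let $a_0\in\mathcal Z$ with $\kappa(a_0)>0$, and let $I\subset\partial\Omega$ be a neighborhood of $a_0$. Then there is a solution collapsing at a point of $I$. If $a_0$ is a local maximum of $\gamma$, this happens for a non-empty open set of initial data.*

Thus, if $\kappa\neq0$ on $\mathcal Z$, all solutions of critical mass are bounded if and only if $\kappa<0$ on $\mathcal Z$. In a round annulus, for instance, collapse occurs on the outer circle but never on the inner one.

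The last result includes the fully parabolic system.

**Theorem 1.3.** *Let $\tau\ge0$. Suppose that for some component $\Gamma$ of $\partial\Omega$ we have $\kappa>0$ at all maximum points of $\gamma|_\Gamma$. Then there is a non-empty open set of data of mass $4\pi$ for which $\rho$ is unbounded. The hypothesis holds i) if $\kappa>0$ on $\Gamma$, and ii) if $\alpha=0$ and $\Omega$ is simply connected.*

We do not treat critical points of $\gamma$ where $\kappa=0$. For $\tau>0$ we do not determine whether the blow-up time is finite.

### 1.5. Outline

Section 2 contains the Kazdan–Warner type identities. In Section 3 we describe concentration and prove global existence. In Section 4 we derive the two components of the shadow flow and deduce the theorems.

## 2. Preliminaries

### 2.1. Conformal coordinates and Green's function

Let $y$ be the Dirichlet Green's function of $\Omega$ with a fixed interior pole, and let $x$ be a local harmonic conjugate. By Hopf's lemma, $z=x+iy$ is a conformal coordinate on a collar of $\partial\Omega=\{y=0\}$. The Euclidean metric has the form $e^{2\sigma}|dz|^2$, and with $A=e^{-2\sigma}$ we have
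$$\sigma_y=-e^\sigma\kappa\ \text{ on }\partial\Omega,\qquad\nabla\theta=A\nabla_z\theta,\qquad\operatorname{div}Y=\operatorname{div}_zY+2Y\cdot\nabla_z\sigma .$$

We identify $a\in\partial\Omega$ with its coordinate. Fix a small $r_0>0$. Let $r=r_a(p)=|z-a|$ on the half-disc $|z-a|\le r_0$, and let $r=r_0$ elsewhere. Then $r$ is comparable to $|p-a|$. Primed quantities refer to a second point $p'$.

For $z,z'$ near $a$ write
$$G=-\frac1{2\pi}\big(\log|z-z'|+\log|z-\bar z'|\big)+H(z,z'). \tag{2.1}$$
The function $H$ is symmetric and satisfies $\Delta_zH=e^{2\sigma}g$, with $H_y=0$ on $\{y=0\}$. Here $g=\alpha G+\beta/m>0$.

The map $p'\mapsto G(\cdot,p')$ is $\frac12$-Hölder continuous with values in $L^4$. By the $W^{2,4}$-estimates, $\nabla_zH$ is therefore $\frac12$-Hölder continuous in $(z,z')$. Scaled Schauder estimates give $|\nabla^jG_a|\le Cr^{-j}$ for $G_a=G(\cdot,a)$ and $j=1,2$. Finally,
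$$\gamma(a)=H(a,a)+\sigma(a)/\pi. \tag{2.2}$$
The operator $\partial_x+\partial_{x'}$ annihilates the logarithms in (2.1). Applying it repeatedly to the equation for $H$ shows that $\gamma$ is smooth.

### 2.2. Kazdan–Warner type identities

Let $\mathcal P$ be the set of smooth positive densities on $\bar\Omega$ of mass $m$. For $\rho\in\mathcal P$ and a vector field $Y$, put $V(Y)=-\int\rho\,Y\cdot\nabla\mu$. Then
$$|V(Y)|^2\le D\int\rho|Y|^2,\qquad\text{and along the flow}\quad\frac d{dt}\int\theta\rho=V(\nabla\theta)\ \text{ for }\theta\in C^1(\bar\Omega). \tag{2.3}$$

If $Y\in C^1(\bar\Omega)$ is tangent to $\partial\Omega$, we may integrate by parts and symmetrize, as in Senba–Suzuki [18]. This gives $V(Y)=\iint k_Y\rho\rho'$, where
$$k_Y(p,p')=\frac{\operatorname{div}Y(p)+\operatorname{div}Y(p')}{2m}+\frac12\big(Y(p)\cdot\nabla_pG+Y(p')\cdot\nabla_{p'}G\big).$$

**Lemma 2.1.** *For such $Y$ we have $|k_Y|\le C\|Y\|_{C^1}$. If $|Y|\le r^2$ and $|\nabla Y|\le r$, then $|k_Y|\le C(r+r')$.*

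*Proof.* The logarithms in (2.1) contribute
$$-\frac1{4\pi}\Big(\frac{(Y(z)-Y(z'))\cdot(z-z')}{|z-z'|^2}+\frac{(Y(z)-\overline{Y(z')})\cdot(z-\bar z')}{|z-\bar z'|^2}\Big). \tag{2.4}$$
Since $Y$ is real on $\{y=0\}$, the extension $Y(\bar z)=\overline{Y(z)}$ is Lipschitz. Thus (2.4) is bounded by $C\sup|\nabla Y|$, the supremum being taken over a half-disc that contains $z$ and $z'$. Near the interior diagonal only the first quotient occurs. All other terms are bounded by $C(|Y|+|\nabla Y|)$ at $p$ and $p'$. This proves the first claim, and the second one when $r,r'<r_0$. In the remaining case the second claim follows from the first. ∎

Let $\chi$ be a cut-off function with $\chi=1$ on $[0,r_0/2]$ and $\chi=0$ on $[3r_0/4,\infty[$. The fields
$$X_0=\chi(y)\partial_x,\qquad X=\chi(r)(z-a)$$
are tangent to $\partial\Omega$ and conformal near $a$.

**Lemma 2.2.** *For all $p,p'$ we have $|k_X|\le C(r+r')$ and*
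$$k_{X_0}=\tfrac12\gamma_x(a)+O(\sqrt r+\sqrt{r'}). \tag{2.5}$$
*For $r,r'\le r_0/2$ we have*
$$\begin{aligned}k_X&=\frac{X\cdot\nabla_z\sigma(z)+X'\cdot\nabla_z\sigma(z')}m+\frac{X\cdot\nabla_zH+X'\cdot\nabla_{z'}H}2\\&=\frac{\gamma_x(a)}4(x+x'-2a)-\frac{e^{\sigma(a)}\kappa(a)}m(y+y')+O\big((r+r')^{3/2}\big).\end{aligned} \tag{2.6}$$

*Proof.* By Lemma 2.1 it suffices to consider $r,r'\le r_0/2$. For $X_0$ the term (2.4) vanishes. For $X$ it equals $-1/2\pi$. Because $m=4\pi$, this cancels the contribution $2/m$ of $\operatorname{div}_zX$, and we obtain the first line of (2.6). Now expand at $(a,a)$, using (2.2), the Hölder continuity of $\nabla_zH$, and $\nabla_zH(a,a)=\big(\frac12\frac d{da}H(a,a),0\big)$. ∎

## 3. Global existence of the flow

### 3.1. Concentration

Densities with large $L^2$-norm and comparatively small dissipation are close to half-bubbles.

**Lemma 3.1.** *Let $\rho_l\in\mathcal P$ satisfy $\lambda_l:=\|\rho_l\|_{L^2}^{-1}\to0$ and $\lambda_l^2D(\rho_l)\to0$. For a subsequence there are $b_l\in\partial\Omega$ and $\Lambda_l$ comparable to $\lambda_l$ such that*
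$$\Big\|\rho_l-\frac{8\Lambda_l^2}{(\Lambda_l^2+|p-b_l|^2)^2}\Big\|_{L^1(\Omega)}\to0 .$$

*Proof.* We drop the index $l$. Elliptic estimates and interpolation give $\|\nabla v\|_{L^4}^2\le C\|\rho\|^2_{L^{4/3}}\le C/\lambda$. Since $2\nabla\sqrt\rho=\sqrt\rho\,(\nabla\mu+\nabla v)$, it follows that $\int|\nabla\sqrt\rho|^2\le C\lambda^{-2}$. The Gagliardo–Nirenberg inequality, applied on a covering by balls of radius $\lambda$, yields
$$\lambda^{-2}=\int\rho^2\le C\Big(\sup_q\int_{B_\lambda(q)\cap\Omega}\rho\Big)\Big(\int|\nabla\sqrt\rho|^2+\lambda^{-2}\Big).$$
Hence some ball $B_\lambda(q)$ carries mass at least $c>0$.

Let $\hat\rho=\lambda^2\rho(q+\lambda\,\cdot)$ and $\hat v=v(q+\lambda\,\cdot)-v(q)$. Then $\sqrt{\hat\rho}$ is bounded in $H^1$ and $\nabla\hat v$ is bounded in $L^4$. A subsequence of the rescaled domains converges to $\mathbb R^2$ or to a half-plane. There we obtain limits $\hat\rho\not\equiv0$ and $\hat v$, where $\hat\rho$ has mass at most $4\pi$.

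Since $\lambda^2D\to0$, the limits satisfy $2\nabla\sqrt{\hat\rho}=\sqrt{\hat\rho}\,\nabla\hat v$, that is, $\hat\rho=ce^{\hat v}$. The term $\alpha v+\beta$ is bounded in $L^2(\Omega)$ and disappears in the limit. So $-\Delta\hat v=\hat\rho$, with Neumann condition in the case of a half-plane. In that case we reflect evenly.

By Chen–Li [5], every solution of $-\Delta w=e^w$ on $\mathbb R^2$ with $\int e^w<\infty$ has the form $e^w=8\Lambda^2(\Lambda^2+|p-b|^2)^{-2}$, and its mass is $8\pi$. The limit domain therefore is a half-plane, $b$ lies on its boundary, and $\hat\rho$ has mass $4\pi$. No mass is lost, so the convergence holds in $L^1(\Omega)$. ∎

### 3.2. Bounds for $\rho$ and $W$

**Lemma 3.2.** *If $W\ge w>0$ on $[t_0,T[$, where $0<t_0<T\le\infty$, then $\rho$ is bounded on $[t_0,T[$.*

*Proof.* Let $u=\|\rho\|_{L^2}^2$. We have $u\le C(w)(1+D)$, since otherwise Lemma 3.1 would give a sequence of densities with $W\to0$.

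Next, $-\Delta v\le\rho$ gives $\frac12u'\le-\int|\nabla\rho|^2+\frac12\int\rho^3$. With $\int\rho^3\le C\|\rho\|_{H^1}u$ and $u\ge m^2/|\Omega|$ we obtain $u'\le Cu^2$. Hence $(\log u)'\le C(1+D)$.

By (1.2), every interval of length one in $[t_0,T[$ contains a time at which $u\le C$. Integrating from such a time, or from $t_0$, we bound $u$. ∎

**Lemma 3.3.** *There are $w_0,C>0$ with the following property. If $W\le w_0$ on $[t_0,T[$, where $t_0>0$, then $W(t)\ge c\,e^{-Ct}$ on $[t_0,T[$ for some $c>0$.*

*Proof.* Fix a ball $B=B_{2R}(q)\Subset\Omega$, let $\zeta=(1-|p-q|^2/R^2)_+$, and set $N=\int\zeta^4\rho$. Then $N\le\int_B\rho\le CW$. We have $\Delta\zeta^4\ge c\zeta^2-C\zeta^3$ and $|\nabla\zeta^4|\le C\zeta^3$, as well as
$$|\nabla\zeta^4(p)-\nabla\zeta^4(p')|\le C|p-p'|(\zeta^2+\zeta'^2).$$
Symmetrizing the singular part of $G$ on $B\times B$, we find for $W\le w_0$ with $w_0$ small
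$$N'=\int\rho\,(\Delta\zeta^4+\nabla\zeta^4\cdot\nabla v)\ge\int\rho\,\big((c-CW)\zeta^2-C\zeta^3\big)\ge-CN .$$
Since $N(t_0)>0$, the claim follows. ∎

*Proof of Theorem 1.1.i).* Suppose that the maximal time $T$ is finite. By (2.3) we have $|W'|\le C\sqrt D$, so by (1.2) the function $W$ has a limit as $t\uparrow T$. By Lemma 3.2 this limit is zero, which contradicts Lemma 3.3. ∎

This part of the theorem is close to the results on the formation of collapses in [18].

## 4. Finite-dimensional dynamics

### 4.1. The tangential component

Write $\langle\theta\rangle=m^{-1}\int\theta\rho$. If $a$ is a center of $\rho$, then $|\langle\theta\rangle-\theta(a)|\le C\sqrt W$ for $\theta\in C^1(\bar\Omega)$.

**Lemma 4.1.** *Let $a$ be a center of $\rho$. Then*
$$|\gamma_s(a)|\le C\big(\sqrt D+W^{1/4}\big). \tag{4.1}$$
*For $\theta\in C^2(\bar\Omega)$ with $\partial_\nu\theta=0$, along the flow we have*
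$$\frac d{dt}\langle\theta\rangle=2\pi\theta_s(a)\gamma_s(a)+e(t),\qquad|e|\le C_\theta W^{1/4}(1+\sqrt D). \tag{4.2}$$

*Proof.* By (2.5), $V(X_0)=8\pi^2\gamma_x(a)+O(W^{1/4})$. With (2.3) this gives (4.1). Moreover $\nabla\theta=A(a)\theta_x(a)X_0+O(r)$, and by (2.3) the remainder contributes $O(\sqrt{WD})$ to $V(\nabla\theta)$. Since $A\theta_x\gamma_x=\theta_s\gamma_s$, we obtain (4.2). ∎

**Lemma 4.2.** *i) If $t_l\to\infty$ and $\rho(t_l)\rightharpoonup4\pi\delta_a$ with $a\in\partial\Omega$, then $a\in\mathcal Z$.*

*ii) If $W(t)\le Ce^{-ct}$ for large $t$, the solution collapses at a point of $\mathcal Z$.*

*Proof.* i) By (1.2) there are $t_l'\in[t_l,t_l+1]$ with $D(t_l')\to0$. By (1.2) and (2.3), also $\rho(t_l')\rightharpoonup4\pi\delta_a$. Now apply (4.1).

ii) The weak limits of $\rho(t)$ form a connected set of point masses, and by i) these are located in $\mathcal Z$. If there is more than one, their locations cover an arc on which $\gamma_s=0$. Choose $\theta$ as in Lemma 4.1, with boundary values supported in this arc and not constant. Then $\theta_s\gamma_s\equiv0$, and $e$ is integrable by (1.2). So $\langle\theta\rangle$ converges, which is a contradiction. The lower bound for $W$ is Lemma 3.3. ∎

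### 4.2. Two modified moments

Mass far from a bubble at $a$ moves according to the generator $\mathcal L_a=\Delta+m\nabla G_a\cdot\nabla$. We construct two functions $\varphi_a^\pm$, both comparable to $r^2$, for which
$$Q_a^\pm:=\mathcal L_a\varphi_a^\pm+\Delta\varphi_a^\pm(a)\quad\text{satisfies}\quad\pm Q_a^\pm\le-cr\ \text{ on }\bar\Omega\setminus\{a\}. \tag{4.3}$$

For $0<\delta<r_0/4$ let $\varphi^-_a=\phi(r)$, where $\phi(0)=0$ and $\phi'(r)=r(1-r/\delta)_+^2$. We have $m\,\partial_rG_a=-4/r+O(1)$ and $\phi''-3\phi'/r=-2(1-r/\delta)_+$. Hence
$$Q_a^-=2A(a)\,r/\delta+O(r)\ \text{ for }r\le\delta,\qquad Q_a^-=2A(a)\ \text{ for }r\ge\delta,$$
where the error term is uniform in $\delta$. Fixing $\delta$ small, we obtain $cr\le Q_a^-\le Cr$.

Next let $\psi_a=e^{-3\pi G_a}$. This function is comparable to $r^3$, and $|\nabla^j\psi_a|\le Cr^{3-j}$ for $j=1,2$. Since $\Delta G_a=g>0$ away from $a$,
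$$\mathcal L_a\psi_a=-3\pi\psi_a\big(\pi|\nabla G_a|^2+g\big)\le-cr .$$
For a large constant $K$, the function $\varphi_a^+=\varphi_a^-+K\psi_a$ thus satisfies (4.3).

Both functions belong to $C^2(\bar\Omega)$ and have vanishing normal derivative. Moreover,
$$\nabla\varphi_a^\pm=A(a)X+E,\qquad |E|\le Cr^2,\quad|\nabla E|\le Cr, \tag{4.4}$$
where $E$ is tangent to $\partial\Omega$. We also have $\partial_a\varphi_a^\pm=-(x-a)+O(r^2)$ near $a$, and $|\partial_a\varphi_a^\pm|\le Cr$ everywhere.

The moments
$$W^\pm(\rho)=\min_{a\in\partial\Omega}\int\varphi_a^\pm\rho$$
are comparable to $W$. Along the flow they are locally Lipschitz. At every time of differentiability, $dW^\pm/dt=V(\nabla\varphi_a^\pm)$ for each minimizing $a$.

### 4.3. The normal component

For a compact set $S\subset\partial\Omega$ let $d_S(\rho)=\min_{a\in S}\int|p-a|^2\rho$. The next proposition is the key to all three theorems.

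**Proposition 4.3.** *Let $S\subset\mathcal Z$ be compact, with $\pm\kappa>0$ on $S$ for one choice of sign. There are $\delta_1,c,C>0$ such that, with the same sign,*
$$\pm\frac d{dt}\log W^\pm\le-c+CD$$
*at almost every time at which $d_S(\rho)\le\delta_1$.*

*Proof.* i) Suppose not. Then there are $\rho_l\in\mathcal P$ with $d_S(\rho_l)\to0$, and minimizers $a_l$ for $W^\pm(\rho_l)$, such that
$$\pm V(Y)>-W^\pm/l+l\,W^\pm D,\qquad Y=\nabla\varphi_{a_l}^\pm. \tag{4.5}$$
We omit the index $l$. A subsequence of the points $a$ converges to a point of $S$. Hence $\gamma_x(a)\to0$ and $\pm\kappa(a)\ge c$.

By Lemma 2.1, $V(Y)$ is bounded, so (4.5) gives $WD\to0$. Half of the mass lies within distance $C\sqrt W$ of $a$, whence $\|\rho\|_{L^2}^{-1}\le C\sqrt W$. Thus Lemma 3.1 applies and yields $b$ and $\Lambda$. The length
$$h=\Lambda+|a-b|$$
satisfies $h\le C\sqrt W$. In particular $h\to0$ and $h\sqrt D\to0$.

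ii) For a large number $L$, split $\Omega$ into
$$\mathcal C=\{r\le Lh\},\qquad\mathcal M=\{Lh<r<2Lh\},\qquad\mathcal O=\{r\ge2Lh\},$$
and set $\ell=\int_{\mathcal O}r\rho$. Below, $c$ and $C$ do not depend on $L$, and $o(1)\to0$ as $l\to\infty$ for fixed $L$.

The set $\mathcal C$ contains $\{|z-b|\le(L-1)\Lambda\}$. The bubble in Lemma 3.1 has first moment $O(\Lambda)$ about $b$. Therefore
$$\varepsilon:=\int_{\Omega\setminus\mathcal C}\rho\le CL^{-2}+o(1),\qquad\int_{\mathcal C}|z-b|\rho\le C\Lambda+o(h),\qquad\int_{\mathcal C}y\rho\ge c\Lambda. \tag{4.6}$$
It follows that
$$\int_{\mathcal C}r\rho\le Ch,\qquad\int_{\mathcal M}r\rho\le\big(C/L+o(1)\big)h,\qquad\int r\rho\le C(h+\ell). \tag{4.7}$$

Since $a$ is a minimizer, we have the balancing condition $\int\partial_a\varphi_a^\pm\,\rho=0$. Hence
$$\Big|\int_{\mathcal C}(x-a)\rho\Big|\le C\ell+\big(C/L+o(1)\big)h .$$
By (4.6), the integral on the left equals $(m-\varepsilon)(b-a)+O(\Lambda)+o(h)$. For large $L$ and $l$ we conclude that
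$$h\le C(\Lambda+\ell). \tag{4.8}$$

iii) We now make the vector field conformal on $\mathcal C$. Let $\zeta$ be a function of $r$ with $\zeta=1$ on $\mathcal C$, $\zeta=0$ on $\mathcal O$, and $|\nabla\zeta|\le C/Lh$. With $E$ as in (4.4), put
$$Z=Y-\zeta E=A(a)X+(1-\zeta)E .$$
By (2.3),
$$|V(Y)-V(Z)|\le C\sqrt D\,L^2h^2=o(h).$$
The field $(1-\zeta)E$ obeys the bounds in (4.4), uniformly in $L$ and $h$. Lemmas 2.1 and 2.2 thus give
$$|k_Z|\le C(r+r'). \tag{4.9}$$

For $p\in\mathcal O$, the definition of $k_Z$ and $Z(a)=0$ give $2m\,k_Z(p,a)=Q_a^\pm(p)$. We claim that
$$|k_Z(p,p')-k_Z(p,a)|\le C\big(r'+r\sqrt{r'}\big)\quad\text{for }p\in\mathcal O,\ p'\in\mathcal C. \tag{4.10}$$
If $r\ge r_0/2$, this follows from the smoothness of $G$ off the diagonal. If $r\le r_0/2$, the contribution of $X$ is estimated by the first line of (2.6). The field $(1-\zeta)E$ vanishes on $\mathcal C$, so it contributes only
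$$\tfrac12E(z)\cdot\big(\nabla_zG(z,z')-\nabla_zG(z,a)\big).$$
Since $r'\le r/2$, this is at most $Cr^2(r'r^{-2}+\sqrt{r'})$ in absolute value. This proves (4.10).

iv) We evaluate $\pm V(Z)=\pm\iint k_Z\rho\rho'$ in three parts.

On $\mathcal C\times\mathcal C$ we have $k_Z=A(a)k_X$. By (2.6), (4.6), (4.7), and $\gamma_x(a)\to0$, this part equals
$$\mp2e^{-\sigma(a)}\kappa(a)\,\frac{m-\varepsilon}m\int_{\mathcal C}y\rho+o(h)\le-c\Lambda+o(h).$$

By (4.3) and (4.10), the sets $\mathcal O\times\mathcal C$ and $\mathcal C\times\mathcal O$ together contribute at most
$$\pm\frac{m-\varepsilon}m\int_{\mathcal O}Q_a^\pm\rho+C\varepsilon h+o(\ell)\le-c\ell+C\varepsilon h+o(\ell).$$

In each remaining pair, either one point lies in $\mathcal M$ or both lie in $\mathcal O$. By (4.7) and (4.9), these pairs contribute at most
$$C\int_{\mathcal M}r\rho+C\varepsilon\int r\rho\le\big(C/L+o(1)\big)(h+\ell).$$

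Adding the three parts, we find
$$\pm V(Y)\le-c(\Lambda+\ell)+\big(C/L+o(1)\big)(h+\ell).$$
Fix $L$ large. For large $l$, (4.8) and (4.7) then give
$$\pm V(Y)\le-c\int r\rho\le-c'W^\pm .$$
This contradicts (4.5). ∎

We integrate the inequality of Proposition 4.3, using (1.2). If $d_S\le\delta_1$ on $[t_0,t_1]$, then
$$W(t_1)\le C_1e^{-c(t_1-t_0)}W(t_0)\quad\text{if }\kappa>0\text{ on }S, \tag{4.11}$$
$$W(t_1)\ge C_1^{-1}W(t_0)\quad\text{if }\kappa<0\text{ on }S. \tag{4.12}$$
The constant $C_1$ depends on the solution only through an upper bound for $F(\rho_0)$.

### 4.4. Conclusion

*Proof of Theorem 1.1.ii).* The sets $S^\pm=\{a\in\mathcal Z;\ \pm\kappa(a)>0\}$ are compact and disjoint, and they cover $\mathcal Z$. We ignore either of them if it is empty. Write $d^\pm=d_{S^\pm}$. Choose $\delta_1$ so small that Proposition 4.3 holds for both sets and that $d^\pm(4\pi\delta_a)\ne\delta_1$ for all $a\in\mathcal Z$. By Lemma 4.2.i) there are $T_0,w>0$ such that
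$$W(t)\ge w\quad\text{whenever }t\ge T_0\text{ and }d^+(t)=\delta_1\text{ or }d^-(t)=\delta_1. \tag{4.13}$$

Let the solution be unbounded. By Lemmas 3.2 and 4.2.i) there are $t_l\to\infty$ with $\rho(t_l)\rightharpoonup4\pi\delta_a$ for some $a\in\mathcal Z$.

Suppose that $a\in S^-$. Let $[t_l',t_l]$ be the maximal interval in $[T_0,t_l]$ ending at $t_l$ on which $d^-\le\delta_1$. By (4.13), $W(t_l')\ge\min\{w,W(T_0)\}$. Then (4.12) contradicts $W(t_l)\to0$.

Hence $a\in S^+$. Choose $l$ with $t_l\ge T_0$, $d^+(t_l)<\delta_1$, and $C_1W(t_l)<w$. By (4.11) and (4.13), $d^+$ never reaches $\delta_1$ after the time $t_l$. So $W$ decays exponentially, and by Lemma 4.2.ii) the solution collapses at a point of $\mathcal Z$. By the preceding paragraph this point lies in $S^+$. ∎

For the other two theorems we need concentrated data of bounded energy. Let $\rho_{b,\epsilon}\in\mathcal P$ be the multiple of $e^{-|p-b|^2/\epsilon^2}$ with mass $4\pi$, where $b\in\partial\Omega$. Then $\rho_{b,\epsilon}\le C\epsilon^{-2}$, and
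$$\int|p-b|^2\rho_{b,\epsilon}<C_0\epsilon^2,\qquad F(\rho_{b,\epsilon})<F_0, \tag{4.14}$$
with constants independent of $b$ and of $0<\epsilon<1$. Indeed, (2.1) gives $G\ge-\frac1\pi\log(r+r')-C$ with $r=r_b$. By Jensen's inequality, $\frac12\int\rho v\ge8\pi\log(1/\epsilon)-C$, while $\int\rho\log\rho\le8\pi\log(1/\epsilon)+C$. Note that the two inequalities in (4.14) define an open set of data.

*Proof of Theorem 1.2.* Let $s$ be arc length with $s(a_0)=0$, and set $f=2\pi\gamma_s$, so that $f(0)=0$. Choose a smooth $\theta$ with $\partial_\nu\theta=0$ and $\theta=s$ on an arc around $a_0$. Let $\xi=\langle\theta\rangle$.

Apply Proposition 4.3 with $S=\{a_0\}$, taking $\delta_1$ so small that all centers lie in this arc when $d_S\le\delta_1$. In this region $d_S\le C(W+\xi^2)$.

Fix a small $\eta>0$ with $[-\eta,\eta]\subset I$, and consider data satisfying (4.14) with $|b|<\eta$ and $\epsilon$ small. Then $\xi(0)=b+O(\epsilon)$. By (4.11) and a continuity argument, we have $d_S<\delta_1$ and $W\le C\epsilon^2e^{-ct}$ as long as $|\xi|\le\eta$. Here $c$ does not depend on $\eta$. On this time interval, (4.2) and (1.2) give
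$$\xi'=f(\xi)+e(t),\qquad\int e^{ct/8}|e(t)|\,dt\le C\sqrt\epsilon. \tag{4.15}$$
In particular, for small $\epsilon$ the function $\xi$ cannot cross a fixed interval on which $f\neq0$ against the direction of $f$.

By Lemma 4.2.ii) it suffices to find data with $|\xi|<\eta$ for all time. We distinguish three cases, where $s_1<s_2$ denote points of $]-\eta,\eta[$.

a) Suppose that $f(s_1)>0>f(s_2)$. Take $b=(s_1+s_2)/2$. Then $\xi$ stays in $[s_1,s_2]$.

b) Suppose that $0\le f(s)\le c|s|/8$ on $[-\eta,0]$. Take $b=-\eta/2$. As long as $-\eta<\xi<0$, (4.15) gives
$$\xi\ge-\eta/2-C\sqrt\epsilon,\qquad -e^{ct/8}\xi\ge\eta/2-C\sqrt\epsilon>0 .$$
Hence $\xi$ stays in $]-\eta,0[$.

c) Suppose that $f(s_1)<0<f(s_2)$. Choose $\eta'>0$ such that the closed $\eta'$-neighborhoods of $s_1$ and $s_2$ lie in $]-\eta,\eta[$ and contain no zero of $f$. Consider the data $\rho_{b,\epsilon}$ with $s_1-\eta'\le b\le s_2+\eta'$.

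Let $B^+$ be the set of $b$ for which there is $t\ge0$ with $\xi(t)>s_2$ and $\xi>s_1$ on $[0,t]$. Define $B^-$ symmetrically. These sets are open and disjoint, and each contains an endpoint of the parameter interval. So some $b$ belongs to neither of them.

For this $b$, the function $\xi$ never leaves $[s_1,s_2]$. Indeed, to leave through $s_2$ it would have to touch $s_1$ first and then cross $[s_1,s_1+\eta']$ upwards, which is impossible. The same argument applies at $s_1$.

If $f$ takes both signs in every neighborhood of $0$, we are in case a) or c). Otherwise $f'(0)=0$, and after possibly reversing the orientation we are in case b) for small $\eta$.

Finally, let $a_0$ be a local maximum of $\gamma$. Then either a) holds, or $\gamma$ is constant on one side of $a_0$ and b) holds for a suitable orientation and small $\eta$. In both cases the argument applies to all data satisfying (4.14). ∎

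*Proof of Theorem 1.3.* We first verify the hypothesis in case ii), case i) being clear. Let $\Phi$ map the unit disc conformally onto $\Omega$, and in this paragraph let $\sigma=\log|\Phi'|$. Let $u$ solve $\Delta u=e^{2\sigma}/|\Omega|$ with $\partial_\nu u=1/2\pi$. Then
$$G(\Phi(z),\Phi(z'))=-\frac1{2\pi}\big(\log|z-z'|+\log|1-z\bar z'|\big)+u(z)+u(z')+\text{const}.$$
The function $J=2\pi u+\sigma$ is strictly subharmonic, and on the unit circle
$$J=\pi\gamma\circ\Phi+\text{const},\qquad\partial_\nu J=1+\partial_\nu\sigma=e^\sigma\kappa\circ\Phi .$$
As in [21], both components of the shadow flow thus come from a single function on the disc. By Hopf's lemma, $\kappa>0$ at every maximum point of $\gamma$.

For $\tau=0$ the assertion follows from Theorem 1.2. For $\tau>0$ we use the flow with $\tau=0$ to construct an energy barrier.

*Step 1: the set $\mathcal U$.* Let $S$ be the set where $\gamma|_\Gamma$ attains its maximum $\gamma_0$, and let $\delta_1$ be given by Proposition 4.3. Choose a smooth $\theta$ with $\partial_\nu\theta=0$, $\theta=\gamma$ on $\Gamma$, and $\theta=\gamma_0-1$ on $\partial\Omega\setminus\Gamma$.

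By Sard's theorem there is an interval $[\gamma_1-2\eta,\gamma_1+2\eta]\subset\,]\gamma_0-1,\gamma_0[$ that contains no critical value of $\gamma|_\Gamma$. We take it so close to $\gamma_0$ that $d_S(4\pi\delta_a)<\delta_1/2$ for all $a\in\partial\Omega$ with $\theta(a)\ge\gamma_1-2\eta$. For small $\epsilon>0$ let
$$\mathcal U=\{\rho\in\mathcal P;\ W<\epsilon^2,\ \langle\theta\rangle>\gamma_1\},\qquad F_*=\inf_{\mathcal U}F .$$
By (4.14), $F_*\le F_0$. Let $\partial\mathcal U$ be the set of $\rho\in\mathcal P$ with $W\le\epsilon^2$ and $\langle\theta\rangle\ge\gamma_1$, and with equality in at least one of these. On $\mathcal U\cup\partial\mathcal U$ we have $d_S\le\delta_1$. By (4.11), this set contains no steady state.

*Step 2: $\inf_{\partial\mathcal U}F>F_*$.* Let $\rho_0\in\partial\mathcal U$ with $F(\rho_0)\le F_0+1$, and solve (1.1) with $\tau=0$. As long as $W\le\epsilon$ and $\langle\theta\rangle\ge\gamma_1-\eta$, we have $d_S\le\delta_1$. Then (4.11) gives $W\le C\epsilon^2e^{-ct}$. Since $\theta_s\gamma_s\ge0$, (4.2) gives $\langle\theta\rangle\ge\gamma_1-C\sqrt\epsilon$. For small $\epsilon$, both conditions therefore persist for all time.

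By Lemma 4.2.ii) the solution collapses at some $a\in\mathcal Z$ with $\theta(a)\ge\gamma_1-\eta$, and hence $\theta(a)>\gamma_1+2\eta$. Thus $\rho(t)\in\mathcal U$ for large $t$, and
$$F(\rho_0)-F_*\ge\int_0^\infty D\,dt .$$

It remains to bound the integral from below, uniformly in $\rho_0$. If $W(0)=\epsilon^2$, then $W$ drops to $\epsilon^2/2$ within a fixed time, and $|W'|\le C\sqrt D$ gives the bound. If $\langle\theta\rangle=\gamma_1$ initially, then $\langle\theta\rangle$ crosses $[\gamma_1,\gamma_1+\eta]$. While it lies in this interval, $|\gamma_s|\ge c$ at the center, so $D\ge c$ by (4.1). At these times $|\langle\theta\rangle'|\le C\sqrt D\le CD$, and therefore $\int D\,dt\ge\eta/C$.

*Step 3: the case $\tau>0$.* We finish by excluding steady states, as in [11]. The functional
$$\mathcal F(\rho,v)=F(\rho)+\frac12\int\big(|\nabla(v-G\rho)|^2+\alpha(v-G\rho)^2\big)$$
decreases along (1.1) at the rate $\int\rho|\nabla(\log\rho-v)|^2+\tau\int v_t^2$. By Step 2, the conditions
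$$W(\rho_0)<\epsilon^2,\qquad\langle\theta\rangle>\gamma_1,\qquad\mathcal F(\rho_0,v_0)<\inf_{\partial\mathcal U}F$$
define a non-empty open set of data. Since $F\le\mathcal F$, the corresponding densities never reach $\partial\mathcal U$.

If $\rho$ were bounded, the solution would be global and, by parabolic regularity, precompact in $C^2(\bar\Omega)$ for $t\ge1$. Along a sequence of times at which the dissipation tends to zero it would converge to a steady state in $\mathcal U\cup\partial\mathcal U$. Steady states do not depend on $\tau$, so this contradicts Step 1. ∎
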